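\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\pmod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}
\title{Completely multiplicative functions of least discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quantitative Erd\H{o}s discrepancy problem for completely multiplicative functions $f:\mb N\to\{-1,+1\}$. We prove that
\[
\max_{x\le N}\Big|\sum_{n\le x}f(n)\Big|\ge(\log N)^{1/2-o(1)}
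\]
uniformly in $f$.

We then show that the exponent $1/2$ is best possible under a weak form of Cram\'er's conjecture. On that hypothesis, modified characters are far from extremal, and the longest completely multiplicative sequence of discrepancy $C$ has length $\exp(C^{2+o(1)})$.

The lower bound rests on a Type II estimate that saves a large power of $\log x$, uniformly for shifts up to $(\log x)^2$. We prove it from a matrix concentration inequality, without counting paths in a divisibility graph.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $f:\mb N\to\{-1,+1\}$ is completely multiplicative and $M_f(x):=\sum_{n\le x}f(n)$. By Tao's solution \cite{Tao} of the Erd\H{o}s discrepancy problem, the quantity
\[
\mathsf D(N):=\min_f\max_{x\le N}|M_f(x)|
\]
tends to infinity. We ask how fast it does so.

Erd\H{o}s \cite{Er} suggested that the discrepancy of every $\pm1$ sequence up to $N$ is $\gg\log N$. This order is attained by the Legendre symbol modulo $q$ with its value at $q$ changed to $1$, as shown by Borwein, Choi and Coons \cite{BCC}. Klurman, Mangerel, Pohoata and Ter\"av\"ainen \cite{KMPT} proved that $M_f(x)=\Omega(\log x)$ for all such \emph{modified characters}, and recorded the belief that no $f$ does better.

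The published lower bounds for $\mathsf D(N)$ are much smaller. McNamara \cite{McN} made Tao's argument quantitative, obtaining a small power of an iterated logarithm. The underlying correlation estimates have since been improved by Helfgott and Radziwi\l\l\ \cite{HR}, Pilatte \cite{Pi}, and Tao and Ter\"av\"ainen \cite{TT}. The last of these saves a very small power of $\log x$ for general multiplicative functions. Our first result is the following.

\begin{theorem}\label{thm:lower}
For every $\varepsilon>0$ and all sufficiently large $N$, we have $\mathsf D(N)\ge(\log N)^{1/2-\varepsilon}$.
\end{theorem}

Our second result indicates that $1/2$ is the true exponent. For an odd prime $q$, let $G_q(N)$ be the least integer $G\ge\log N$ such that every interval $(u,u+G]\subset(0,N^2]$ contains both a prime quadratic residue and a prime quadratic non-residue modulo $q$.

\begin{theorem}\label{thm:upper}
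Let $q$ be an odd prime and let $N$ be large. There is a completely multiplicative $f:\mb N\to\{-1,+1\}$ with
\[
\max_{x\le N}|M_f(x)|\ll_q\big(\log N\,\log G_q(N)\big)^{1/2}\log\log N,
\]
and with $f(p)=(\frac pq)$ for all primes $p\le\exp(\sqrt{\log N})$ other than $q$.
\end{theorem}

Cram\'er's model predicts that $G_q(N)\ll_q(\log N)^{2+o(1)}$. We need only the much weaker hypothesis
\begin{equation}\label{eq:gaps}
\log G_q(N)=(\log N)^{o(1)}\qquad(N\to\infty).
\end{equation}

\begin{cor}\label{cor:sharp}
a) If \eqref{eq:gaps} holds for $q=3$, then $\mathsf D(N)=(\log N)^{1/2+o(1)}$.

b) If \eqref{eq:gaps} holds for each fixed odd prime $q$, then there is a single completely multiplicative $f:\mb N\to\{-1,+1\}$ with $\max_{x\le N}|M_f(x)|=(\log N)^{1/2+o(1)}$ along a sequence $N\to\infty$.
\end{cor}

The longest completely multiplicative sequences of discrepancy $C=2$ and $C=3$ have lengths $246$ and $127645$ (see \cite{LGS}). These are about $\exp(1.38C^2)$ and $\exp(1.31C^2)$, in keeping with part a).

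\begin{remark}
Theorems \ref{thm:lower} and \ref{thm:upper} are unconditional. However, known bounds for prime gaps are too weak for Theorem \ref{thm:upper} to improve on $\log N$, so the optimality of the exponent is conditional. Neither theorem treats sequences that are not completely multiplicative.
\end{remark}

The main step towards Theorem \ref{thm:lower} is an inverse theorem, which applies to partial sums almost as large as $\log X$.

\begin{theorem}[Inverse theorem]\label{thm:inverse}
Fix $0<\delta<1/100$, let $X\to\infty$, and put
\[
z_1:=\exp((\log X)^{1-\delta/3}),\qquad z_2:=\exp((\log X)^{1-\delta/9}).
\]
Suppose that $|M_f(u)|\le(\log X)^{1-20\delta}$ for all $u\le X$. Then there is a real primitive character $\chi$ of conductor at most $z_1$ such that, uniformly in $f$,
\[
\sum_{\substack{z_1<p\le z_2\\ f(p)\ne\chi(p)}}\frac1p=o(1).
\]
\end{theorem}

\subsection{Proof ideas}

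If the partial sums are bounded by $C$, then each value $f(n)$ is on average cancelled by its neighbours within distance about $C^2$. Our Type II estimate (Proposition \ref{prop:II}) shows that, unless $f$ is structured, only neighbours that are nearly prime can do this. There are too few of these when $C\le(\log X)^{1-\varepsilon}$, and Theorem \ref{thm:inverse} follows.

Type II estimates of this kind come from the determinant method of OpenAI \cite{OAI}, developed by L\"u, Wang and Wu \cite{LWW}, Lichtman \cite{Li} and Hughes \cite{Hu} for fixed shifts and coefficients of M\"obius or prime type. From that method, as explained in \cite{Li}, we take the determinant equation, the dilation by an auxiliary factor, the notion of a good vector and the cancellation on minor arcs. Those works finish by analysing long paths, in the spirit of \cite{HR,Pi}. We instead use two kinds of divisors. A smooth divisor gives the graph large degree, and a single larger prime is the only source of randomness. The divisibility conditions can then be removed by a standard inequality for sums of independent matrices.

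Once $f$ is close to a character $\chi$ on large primes, we use a quantitative form of the rotation trick of \cite{KMPT}. If $f$ and $\chi$ differ at more than a constant times $C$ primes below $z$, then $f$ has a run of more than $2C$ equal values below roughly $z^{C}$. Otherwise $f$ is a modified character up to $z$, and $C$ is at least about $\log z$. These two cases balance at $C=\sqrt{\log N}$.

For Theorem \ref{thm:upper} we correct the partial sums of a modified character by changing its sign at a sparse set of primes. Each change disturbs the multiples of that prime. We make the changes in groups modelled on M\"obius inversion, and place these groups at random so that the remaining disturbances do not accumulate.

\subsection{Notation}
The letter $p$ denotes a prime, $e(\theta):=e^{2\pi i\theta}$, and $\|\theta\|$ is the distance from a real number $\theta$ to $\mb Z$. For sequences $\|\cdot\|$ is the $\ell^2$ norm. For matrices it is the operator norm, and for random variables $\|\cdot\|_r$ is the $L^r$ norm. We use the basic tools of analytic number theory in \cite{IK} without further reference.

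\section{A Type II estimate}\label{sec:II}

Fix $0<\delta<1/100$; implied constants may depend on $\delta$. Let $X$ be large, let $X^{1/2}\le x\le X$, and put $L:=\log X$ and
\[
y:=L^{1/10},\quad A:=L^{200},\quad R:=A^{10},\quad Q:=e^{L^\delta},\quad P^*:=e^{L^{1-2\delta}},\quad Z:=e^{L^{1-\delta/2}}.
\]
Let $\mc A$ be the set of $y$-smooth integers in $(A,2A]$, so that $|\mc A|\asymp A$ by Dickman's theorem. Let $\mc Q$ be the set of primes in $(Q,2Q]$, and let $\mc U:=\{aq:a\in\mc A,\ q\in\mc Q\}$.

\begin{defn}
A \emph{basic function of level $S$} is a function $1_I(m)1_{m\equiv c\pmod k}m^{it}$, where $I\subset[X^{1/3},X^2]$ is an interval, $|t|\le xS$, and $k\le S$ has no prime factor in $(Q,Q^4]$. A function is \emph{structured of level $S$} if it is a linear combination of these whose coefficients have absolute sum at most $S$.
\end{defn}

A product of structured functions of levels $S_1,S_2\ge2$ is structured of level $S_1S_2$.

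\begin{lemma}\label{lem:vdc}
There is an absolute $c_0>0$ such that, for any interval $I\subset[X^{1/4},X^2]$, any $|t|\le X^3$ and any class $c\pmod k$,
\[
\sum_{m\in I,\ m\equiv c\pmod k}m^{it-1}=\frac1k\int_Iu^{it-1}\,du+O(X^{-c_0}).
\]
\end{lemma}

\begin{proof}
This is trivial if $k>X^{1/8}$. Otherwise split $I$ into pieces contained in intervals $[V,2V]$. If $|t|\le V/k$, the sum and the integral over a piece differ by $O(1/V)$. If $|t|>V/k$, both are $O(X^{-c})$ for some absolute $c>0$; for the sum this follows from van der Corput's derivative tests, as $|t|\le(V/k)^{24}$.
\end{proof}

\begin{prop}[Type II estimate]\label{prop:II}
Let $Q^2\le P\le P^*$. Let $\beta$ be $1$-bounded and supported on the primes in $(P,2P]$. Let $\alpha$ be supported on $[x/(4P),20x/P]$ and satisfy the following.
\begin{enumerate}[(a)]
\item $\|\alpha\|^2\ll Lx/P$.
\item $\sum_{m\equiv c\pmod k}\alpha(m)m^{it}\ll x/(PZ)$ for all $c$, all $k\le R^2$ and all $|t|\le xZ$.
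\item $|\alpha(m)|^2\le Q^2\sum_{v\mid m,\ v\le Q^2}\nu(m/v)$, where $\nu\ge0$ is structured of level $Z^{50}$, is supported on $[1,x]$, and has $\sum_m\nu(m)\ll x$.
\end{enumerate}
Then, for $F:=\alpha*\beta$ and every integer $0<|h|\le L^2$,
\begin{equation}\label{eq:II}
\sum_{w\in\mb Z}\Big|\sum_{U\in\mc U}f(U)F(Uw+h)\Big|^2\ll xQA^{3/4}L^4.
\end{equation}
\end{prop}

The trivial bound has $A$ in place of $A^{3/4}$. Condition (c) is a substitute for the boundedness of $\alpha$. The proof occupies the rest of this section.

\subsection{Opening the square}

Put $\tilde F:=|\alpha|*|\beta|$. Then $\tilde F(n)^2\le L\sum_{pm=n,\,P<p\le2P}|\alpha(m)|^2$, so $\|\tilde F\|^2\ll L^2x$. For given $m$ and $U\in\mc U$, the congruence $pm\equiv h\pmod U$ has $O(|h|P/U)$ solutions $p\le 2P$. Hence $\sum_{U,w}|F(Uw+h)|^2\ll L^4x$.

Expand \eqref{eq:II} as a sum over $U_i=a_iq_i$, $i=1,2$. For each $U_1$, only $O(A^{3/4}Q)$ values of $U_2$ have $q_1=q_2$ or $(a_1,a_2)>\sqrt A$. These pairs therefore contribute an acceptable amount.

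For the other pairs, write $n_i=U_iw+h$. Such an integer $w$ exists exactly when $a_2\mid n_2-h$ and $u=0$, where
\[
\Delta:=U_1n_2-U_2n_1,\qquad u:=\Delta-h(U_1-U_2).
\]
By averaging over all partitions $\mc Q=\mc Q_1\sqcup\mc Q_2$, we may assume that $q_i\in\mc Q_i$. It thus suffices to bound $\Sigma(1_{\{0\}})$, where
\[
\Sigma(\phi):=\sum_{\substack{a_1,a_2\in\mc A\\(a_1,a_2)\le\sqrt A}}\ \sum_{q_i\in\mc Q_i}f(U_1U_2)\sum_{\substack{n_1,n_2\\ a_2\mid n_2-h}}\overline{F(n_1)}F(n_2)\phi(u).
\]

Fix a smooth function $\psi$ supported on $[-1,1]$ with integral $1$. Put $Y:=Q/R^2$ and
\[
K(u):=\frac1Y\psi\Big(\frac uY\Big)\sum_{k\le R}\ \sum_{\substack{c\pmod k\\(c,k)=1}}e(cu/k),\qquad \widehat K(\theta):=\sum_{u\in\mb Z}K(u)e(-\theta u).
\]
Then $K\ll R^2/Y$. By Poisson summation, $\widehat K\ll1$ and
\begin{equation}\label{eq:Khat}
\widehat K(\theta)=1+O(1/R)\qquad\text{if }|\theta-c/k|\le R/Q\text{ for some }k\le R.
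\end{equation}
We bound $\Sigma(K)$ and $\Sigma(1_{\{0\}}-K)$ separately. In both sums
\[
|\Delta|\le \Delta_0:=5L^2AQ<P.
\]

\subsection{The major arcs}

The next proof uses a large values argument of the kind found in \cite{MR}.

\begin{lemma}\label{lem:major}
We have $\Sigma(K)\ll xQ$.
\end{lemma}

\begin{proof}
At the cost of a factor $L^{O(1)}$, fix $a_1,a_2$, the fraction $c/k$, and the classes of $q_1,q_2,n_1,n_2$ modulo $a_2k\le R^2$. The remaining weight $\psi(u/Y)$ is a smooth function of
\[
\eta:=x\log\frac{U_1n_2}{U_2n_1},\qquad\log\frac{q_1}Q,\qquad\log\frac{q_2}Q,\qquad\log\frac{n_1}x,
\]
since $\Delta=U_2n_1(e^{\eta/x}-1)$. The last three variables are bounded, the weight vanishes unless $\eta\ll L^2$, and its derivatives of bounded order are $L^{O(1)}$. Insert smooth cutoffs in the last three variables and apply Fourier inversion. It then suffices to bound
\begin{equation}\label{eq:mellin}
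L^{O(1)}\int_{\mb R}\frac{|B(x\tau+\tau_1)F_1(x\tau+\tau_2)F_2(x\tau)|}{(1+|\tau|)^3}\,d\tau
\end{equation}
uniformly in $\tau_1,\tau_2$. Here $B(t)=\sum f(q_1)q_1^{it}$ and $F_i(t)=\sum F(n_i)n_i^{it}$, with the variables in their fixed classes, and the sum over $q_2$ has been bounded trivially.

By the mean value theorem, $|F_i|^2$ has mean $O(L^2x)$ on every interval of length $x$. So the range $|\tau|>Z$, and the set on which $|B|\le Q\exp(-L^{\delta/3})$, contribute $O(xQ)$ to \eqref{eq:mellin}.

Let $j:=\lceil L^{1-\delta}\rceil$, so that $Q^j\ge x$. The integral of $|B|^{2j}$ over any interval of length $x$ is $\ll(2Q)^jj!\,Q^j$. Hence the subset of such an interval on which $|B|>Q\exp(-L^{\delta/3})$ has measure at most $\exp(O(L^{1-2\delta/3}))\le Z^{1/2}$. For $|\tau|\le Z$ we have $F_2(x\tau)\ll x/Z$ by (b), while $F_1\ll Lx$ always. The rest of \eqref{eq:mellin} is therefore $\ll L^{O(1)}xQZ^{-1/2}$.
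\end{proof}

\subsection{The minor arcs as a matrix}

Write $n_i=p_im_i$, and set $s_1:=q_1m_2$ and $s_2:=q_2m_1$. Then
\begin{equation}\label{eq:det}
\Delta=a_1s_1p_2-a_2s_2p_1,\qquad u=a_1(p_2s_1-hq_1)-a_2(p_1s_2-hq_2),
\end{equation}
and the condition $a_2\mid n_2-h$ becomes $a_2\mid p_2s_1-hq_1$.

If $p_i\mid s_i$ for some $i$, then $p_i\mid\Delta$ and so $\Delta=0$. This forces $u\ne0$ and $q_i\mid n_i$ for both $i$. Such terms contribute $\ll L^{O(1)}\|\tilde F\|^2\ll xQ$, and we discard them.

Let $J:=\lceil y^2\rceil$ and $M:=\prod_{p\le y}p^{3J}$, so that $\log M\ll L^{3/10}$. Let $\mc D$ and $\mc D^+$ be the sets of $y$-smooth integers with all exponents less than $J$ and $J+\lceil\log(2A)/\log 2\rceil$, respectively. Then $\mc D\mc A\subset\mc D^+$ and $|\mc D^+|\ll|\mc D|$.

A \emph{row} ($i=1$) or \emph{column} ($i=2$) is a quadruple $\mathbf v_i=(d_i,q_i,s_i,p_i)$ with
\[
d_i\in\mc D^+,\qquad q_i\in\mc Q_i,\qquad s_i\in\mb Z,\qquad P<p_i\le2P,\qquad p_i\nmid s_i.
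\]
Its \emph{position} is $\zeta_i:=d_is_i/p_i$. We do not require that $q_i\mid s_i$; when this holds we call $\mathbf v_i$ \emph{active}. We call $\mathbf v_i$ \emph{good} if
\begin{equation}\label{eq:good}
s_in\not\equiv j\pmod{p_i}\qquad\text{whenever }|n|\le PQ^{-1/2}\text{ and }0<|j|\le R.
\end{equation}
Put $\wt(\mathbf v_i):=1$ if $\mathbf v_i$ is good and $\wt(\mathbf v_i):=Q^{-1/10}$ otherwise. Define
\[
T(\mathbf v_1,\mathbf v_2):=\wt(\mathbf v_1)\wt(\mathbf v_2)\sum_{\substack{d\in\mc D,\ a_1,a_2\in\mc A\\ da_1=d_1,\ da_2=d_2\\(a_1,a_2)\le\sqrt A}}1_{a_2\mid p_2s_1-hq_1}\big(1_{u=0}-K(u)\big),
\]
with $u$ given by \eqref{eq:det}. In each term,
\begin{equation}\label{eq:pos}
\zeta_1-\zeta_2=d\Delta/(p_1p_2).
\end{equation}

Define vectors supported on the active rows and columns by
\[
\xi_1(\mathbf v_1):=\frac{f(d_1q_1)\alpha(s_1/q_1)\overline{\beta(p_1)}}{\wt(\mathbf v_1)},\qquad
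\xi_2(\mathbf v_2):=\frac{f(d_2q_2)\overline{\alpha(s_2/q_2)}\beta(p_2)}{\wt(\mathbf v_2)}.
\]
Since $f(d_1d_2)=f(a_1a_2)$, we have
\begin{equation}\label{eq:form}
\Sigma(1_{\{0\}}-K)=|\mc D|^{-1}\,\xi_1^{\mathsf T}T\xi_2+O(xQ).
\end{equation}

Given $m$ and $p\nmid m$, few $q\in\mc Q$ make \eqref{eq:good} fail for $s=qm$. Indeed, for each $j$ the non-zero integer $qn$ lies in a fixed class modulo $p$ and has size at most $2PQ^{1/2}$. This leaves $O(RLQ^{1/2})$ choices of $q$ in all. Hence, by (a),
\begin{equation}\label{eq:xi}
\|\xi_i\|^2\ll|\mc D|QLx.
\end{equation}

Let $\Pi_{q,r}$ be the coordinate projection onto the rows or columns with $q_i=q$ and $\zeta_i\equiv r\pmod q$.

\begin{lemma}[The blocks of $T$ are small]\label{lem:blocks}
For $q_i\in\mc Q_i$ and all $r_1,r_2$,
\[
\|\Pi_{q_1,r_1}T\|^2+\|T\Pi_{q_2,r_2}\|^2\ll L^2A^{3/2}Q,\qquad\|\Pi_{q_1,r_1}T\Pi_{q_2,r_2}\|^2\ll A.
\]
Moreover, even without the weights, all absolute row and column sums of $T$ are at most $L^{O(1)}Q$.
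\end{lemma}

\begin{proof}
Given a row and $a_1,a_2,q_2,u$, equation \eqref{eq:det} determines $p_2$ modulo $p_1$, and hence determines the column. This and its mirror image prove the last assertion.

Write $T=T^0-T^1$ according to the terms $1_{u=0}$ and $K(u)$. Call the absolute sum of a row over the columns in one $\Pi_{q_2,r_2}$ a \emph{block sum}. We claim that
\begin{enumerate}[(i)]
\item the block sums of $T^1$ are at most $L^{O(1)}/Q$;
\item the block sums of $T^0$ are at most $\sqrt A$;
\item the row sums of $T^0$ are $O(L^2AQ)$.
\end{enumerate}
The same proofs apply to columns, because when $u=0$ the conditions $a_2\mid p_2s_1-hq_1$ and $a_1\mid p_1s_2-hq_2$ are equivalent. The lemma then follows from Schur's test, applied to $T^0$ and $T^1$ separately.

(i) Fix $a_1,a_2$. By \eqref{eq:det} and \eqref{eq:pos}, the point $(\Delta,p_2)$ lies in the lattice
\[
\Delta\equiv a_1s_1p_2\pmod{p_1},\qquad d\Delta\equiv(\zeta_1-r_2)p_1p_2\pmod{q_2}
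\]
of determinant $p_1q_2$, and it determines the column. Two such points cannot be proportional. For since $p_2$ is a prime exceeding $|\Delta|$, both would have $\Delta=0$ and hence $p_2=p_1$. Order the points by slope. Consecutive points form with the origin non-overlapping triangles of area at least $p_1q_2/2$, inside a box of area $4\Delta_0P$. So there are $O(\Delta_0/Q)=L^{O(1)}$ points, and (i) follows.

For a row that is not good, (ii) and (iii) follow from the first sentence of the proof and the weight $Q^{-1/10}$. Suppose then that the row is good. If $u=0$, then
\begin{equation}\label{eq:modp}
a_1s_1p_2\equiv h(a_1q_1-a_2q_2)\pmod{p_1}.
\end{equation}

(ii) By \eqref{eq:pos} we have $(\zeta_1-r_2)p_1p_2\equiv hd_1q_1\not\equiv0\pmod{q_2}$, which determines $p_2$ modulo $q_2$. If $(a_1,a_2,p_2)$ and $(b_1,b_2,p_2+kq_2)$ both occur, then $|k|\le P/Q$, and \eqref{eq:modp} gives
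\[
s_1\cdot ka_1b_1\equiv h(a_2b_1-a_1b_2)\pmod{p_1}.
\]
By \eqref{eq:good}, $a_1/a_2=b_1/b_2$. At most $\sqrt A$ pairs have a given ratio and greatest common divisor at most $\sqrt A$.

(iii) Fix $a_1,a_2$. The condition $a_2\mid p_2s_1-hq_1$ confines $p_2$ to at most $|h|$ classes $c\pmod{a_2}$. Fix one and write $p_2=c+a_2k$ with $0\le k\le2p_1/A$. By \eqref{eq:modp}, $q_2\vartheta$ lies in a fixed arc of length $2/A$ modulo $1$, where $\vartheta:=h\,\overline{a_1s_1}/p_1$ and the bar denotes inversion modulo $p_1$. By \eqref{eq:good}, $\|j\vartheta\|\ge Q^{-1/2}/(4A)$ for $1\le j\le A$. The Erd\H{o}s--Tur\'an inequality leaves $O(Q/A)$ choices of $q_2$, which proves (iii).
\end{proof}

\begin{lemma}[Cancellation without the divisibility conditions]\label{lem:ideal}
We have $\|T\|\ll Q$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:blocks}, the rows that are not good form a matrix of norm at most $L^{O(1)}Q^{9/10}$. For the good rows, drop the column weights and fix $a_1,a_2$ and $p_2\pmod{a_2}$, at the cost of a factor $O(A^3)$. The condition $a_2\mid p_2s_1-hq_1$ now only restricts the rows, and the matrix is a direct sum over $d$. Write
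\[
1_{u=0}-K(u)=1_{|\Delta|\le \Delta_0}\int_0^1(1-\widehat K(\theta))\,e(\theta\Delta)\,e(-\theta ha_1q_1)\,e(\theta ha_2q_2)\,d\theta.
\]
By Cauchy--Schwarz and Parseval's identity in $q_1$ and $q_2$, the norm is at most $\sup_\theta|1-\widehat K(\theta)|\,\|S_\theta\|$, where
\[
S_\theta(v,v'):=e(\theta\det(v,v'))1_{|\det(v,v')|\le \Delta_0}.
\]
Here $v=(a_1s_1,p_1)$ runs over the vectors coming from good rows, and we may let $v'$ run over all integer vectors with second coordinate in $(P,2P]$.

Fix $v$, and give $v'=(m,n)\in\mb R^2$ the norm $\max(|\det(v,v')|/\Delta_0,|n|/P)$. The unit ball has area $\asymp \Delta_0$. Let $e_1,e_2$ be a basis of $\mb Z^2$ attaining the successive minima $1/K_1\le1/K_2$, so that $K_1K_2\asymp \Delta_0$. Since $\det(v,v')\equiv s_1a_1n\pmod{p_1}$, condition \eqref{eq:good} shows that no non-zero integer vector has norm at most $R/\Delta_0$. Thus $K_1\le \Delta_0/R$ and $R\ll K_2\ll\sqrt{\Delta_0}$. Vectors of norm $O(1)$ have coordinates $O(K_1)$ and $O(K_2)$ in this basis.

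If a row $\tilde v$ shares a column with $v$, then $|\det(v,\tilde v)|\le4\Delta_0$. So $v-\tilde v=l_1e_1+l_2e_2$ with $l_i\ll K_i$. The common columns are the lattice points of a convex set. Summing along lines parallel to $e_1$ gives
\[
(S_\theta S_\theta^*)(v,\tilde v)\ll K_2\min(K_1,\|\theta l_2\|^{-1}).
\]
Choose a reduced fraction $c/k$ with $k\le Q/R$ and $|\theta-c/k|\le R/(kQ)$. Summing over $l_1,l_2$ with Vinogradov's lemma, we find that
\[
\|S_\theta\|^2\ll\max_v\Delta_0(K_2/k+1)(K_1+kL)\ll \Delta_0^2(1/k+L/R).
\]
If $k\le R$ we also use \eqref{eq:Khat}. In all cases $|1-\widehat K(\theta)|\,\|S_\theta\|\ll \Delta_0(L/R)^{1/2}\ll Q/A^3$.
\end{proof}

\subsection{Restoring the divisibility conditions}

We use the matrix moment inequality of Chen, Gittens and Tropp \cite[Theorem A.1]{CGT}, in the following form. If $B_j$ are independent positive semidefinite matrices of dimension $e^{O(\ell)}$ with $\|B_j\|\le b$, and $\ell\ge2$, then
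\begin{equation}\label{eq:CGT}
\Big(\mb E\Big\|\sum_jB_j\Big\|^\ell\Big)^{1/\ell}\ll\Big\|\sum_j\mb EB_j\Big\|+\ell b.
\end{equation}
We take $\ell:=\lceil L^{1-2\delta}\rceil$.

The translation $s_i\mapsto s_i+p_iM/d_i$ adds $M$ to every position and preserves $T$. By \eqref{eq:pos}, non-zero entries join positions at distance at most $M$. Let $T'$ be the submatrix with $\zeta_1\in[0,M)$ and $\zeta_2\in[-M,2M)$. Its dimensions are $e^{O(\ell)}$. The submatrix of $T$ formed by the active columns and the active rows with $\lfloor\zeta_1/M\rfloor=j$ is a copy of
\[
T_j:=\Pi_1T'\Pi_2,\qquad\Pi_i:=\sum_{q\in\mc Q_i}\Pi_{q,-jM}.
\]

Suppose first that $j$ is uniformly random modulo $\prod_{q\in\mc Q}q$, so that the classes $-jM\pmod q$ are independent and uniform. For any fixed matrix $S$ of the same size as $T'$, \eqref{eq:CGT} applied to $S\Pi_2S^*$ gives
\[
(\mb E\|S\Pi_2\|^{2\ell})^{1/\ell}\ll Q^{-1}\|S\|^2+\ell\max_{q,r}\|S\Pi_{q,r}\|^2,
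\]
and likewise for $\Pi_1S$. Apply this to $S=\Pi_1T'$ conditionally on $\Pi_1$. Then apply it on the other side to $T'$ and to each $T'\Pi_{q,r}$. The maximum over $q,r$ costs a factor $(4Q^2)^{1/\ell}\ll1$. Lemmas \ref{lem:blocks} and \ref{lem:ideal} now give
\[
(\mb E\|T_j\|^{2\ell})^{1/\ell}\ll1+\ell L^2A^{3/2}+\ell^2A\ll\mc N^2,\qquad\mc N:=L^{3/2}A^{3/4}.
\]
Hence $\Theta(j):=\operatorname{tr}(T_jT_j^*)^\ell\ge 0$ satisfies $\mb E\Theta\le e^{O(\ell)}\mc N^{2\ell}$.

We transfer this to the values of $j$ that actually occur. Expanding the trace expresses $\Theta$ as a linear combination of indicators of residue classes whose moduli are products of at most $2\ell$ primes of $\mc Q$. By Lemma \ref{lem:blocks}, the coefficients have absolute sum at most $e^{O(\ell)}(L^{O(1)}Q)^{2\ell}=X^{o(1)}$. Let $\xi_{1,j}$ be the part of $\xi_1$ with $\lfloor\zeta_1/M\rfloor=j$. By (c),
\[
\sum_j\Theta(j)\|\xi_{1,j}\|^2\le Q^3\sum_{d_1,q_1,p_1}\ \sum_{v\le Q^2}\sum_m\nu(m)\,\Theta\Big(\Big\lfloor\frac{d_1q_1vm}{p_1M}\Big\rfloor\Big).
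\]
Fix the outer variables and a class $m=c+kp_1M$. The argument of $\Theta$ is then $j_0+d_1q_1vk$ for some $j_0$. The moduli occurring in $\nu$, and also $p_1M$, are coprime to the primes of $\mc Q$. So by Lemma \ref{lem:vdc} and partial summation, the sum over this class equals
\[
\mb E\big(\Theta(j)\ \big|\ j\equiv j_0\pmod q\text{ for all }q\in\mc Q\text{ dividing }q_1v\big)\sum_{m\equiv c\pmod{p_1M}}\nu(m)+O(xX^{-c_0/2}).
\]
At most two primes are conditioned on, so the expectation is at most $4Q^2\,\mb E\Theta$. There are $e^{O(\ell)}$ choices of the outer variables and the class. Therefore
\[
\sum_j\Theta(j)\|\xi_{1,j}\|^2\le e^{O(\ell)}\mc N^{2\ell}x.
\]

For any $b>0$ we have $\|T_j\|^2\le(b\mc N)^2(1+(b\mc N)^{-2\ell}\Theta(j))$. Taking $b$ to be a large constant and using \eqref{eq:xi}, we conclude that
\[
|\xi_1^{\mathsf T}T\xi_2|\ll\|\xi_2\|\Big(\sum_j\|T_j\|^2\|\xi_{1,j}\|^2\Big)^{1/2}\ll\mc N|\mc D|QLx.
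\]
Together with \eqref{eq:form} and Lemma \ref{lem:major}, this proves Proposition \ref{prop:II}. \qed

\section{Proof of Theorem \ref{thm:lower}}

\subsection{Reduction to pretentious functions}

In this subsection we prove Theorem \ref{thm:inverse}. We assume its hypothesis and keep the parameters of Section \ref{sec:II}. Call an integer \emph{rough} if it has no prime factor up to $y$.

\begin{lemma}[Removing the structured part]\label{lem:decomp}
Let $\phi$ be a $1$-bounded function on a finite set $\mc I$ of positive integers, and let $S\ge2$. Then $\phi=\phi_1+\phi_2$ on $\mc I$, where $\phi_2$ is structured of level $S$ and, in $\ell^2(\mc I)$,
\[
\|\phi_1\|^2+\|\phi_2\|^2\le|\mc I|,\qquad\Re\langle\phi_1,\phi\rangle\ge\|\phi_1\|^2,\qquad|\langle\phi_1,b\rangle|\le|\mc I|/S
\]
for every basic function $b$ of level $S$.
\end{lemma}

\begin{proof}
The restrictions to $\mc I$ of the structured functions of level $S$ form a compact convex set. Let $\phi_2$ be its nearest point to $\phi$. Then $\Re\langle\phi_1,g\rangle\le\Re\langle\phi_1,\phi_2\rangle$ for all $g$ in the set. Take $g=0$ for the first two claims and $g=e(\theta)Sb$ for the third.
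\end{proof}

\begin{prop}\label{prop:structured}
Let $X^{1/2}\le W\le X^{3/4}$ and $x:=AQ^3W$. There is a structured function $g_W$ of level $Z^{11}$, supported on the rough integers in $(W,2W]$, such that
\[
\sum_{\substack{W<w\le2W\\ w\text{ rough}}}|f(w)-g_W(w)|^2\ll WL^{-6\delta}.
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:decomp} with $S=Z^{10}$ to $f$ on the rough integers in $(W,2W]$. Write $\gamma$ and $g_W$ for $\phi_1$ and $\phi_2$, extended by zero. Since $\prod_{p\le y}p\le Z$, the function $g_W$ is structured of level $Z^{11}$. We must bound $\|\gamma\|$.

\emph{A test function.} Let $\beta_0$ be the restriction of $f$ to the primes in $(Q^2,2Q^2]$, and put
\[
\Phi:=(f1_{\mc U})*\beta_0*\gamma.
\]
This is supported on $(x,16x]$. By complete multiplicativity and Lemma \ref{lem:decomp},
\begin{equation}\label{eq:signal}
\Re\sum_n\Phi(n)f(n)\gg xL^{-2\delta}\,\|\gamma\|^2/W.
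\end{equation}

The structured function $\nu:=2\cdot1_{(W,2W]}+2|g_W|^2$ majorizes $|\gamma|^2$ and has sum $O(W)$. Let $\omega_0(w)$ count the prime factors of $w$ in $(Q,2Q^2]$. These primes do not divide the moduli in $\nu$, so Lemma \ref{lem:vdc} gives $\sum_w\nu(w)(2+\omega_0(w))^2\ll W$. Also, a product $Upw$ with $w$ rough has at most $(2+\omega_0(w))^2$ representations in the convolution defining $\Phi$. By Cauchy--Schwarz,
\begin{equation}\label{eq:norms}
\|\Phi\|^2\ll x,\qquad\|\beta_0*\gamma\|^2\ll\frac x{AQ},\qquad\|(f1_{\mc U})*\gamma\|^2\ll\frac x{Q^2}.
\end{equation}
Hence, for any $F$ and $h$ as in Proposition \ref{prop:II},
\begin{equation}\label{eq:orth}
\sum_n\Phi(n)F(n+h)\ll\Big(\frac x{AQ}\cdot xQA^{3/4}L^4\Big)^{1/2}=xL^{-23}.
\end{equation}

We may take $F=\overline\Phi$, with $P=Q^2$, $\beta=\beta_0$ and $\alpha=(f1_{\mc U})*\overline\gamma$. Here (a) follows from \eqref{eq:norms}, (b) from Lemma \ref{lem:decomp}, and (c) holds with the above $\nu$. Put $H:=\lfloor L^{2-23\delta}\rfloor$ and $S_H\phi(n):=\sum_{1\le j\le H}\phi(n+j)$. It follows that
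\begin{equation}\label{eq:short}
\|S_H\Phi\|^2\ll Hx.
\end{equation}

\emph{Decomposing $f$.} Let $P$ run over the numbers $2^jQ^4\le P^*/2$, $j\ge0$. Let $\beta_P$ be the restriction of $f$ to the primes in $(P,2P]$, and let $\omega_1(m)$ count the prime factors of $m$ in the union of these intervals. Let $\alpha_P$ be the restriction of $f/(1+\omega_1)$ to $[x/(4P),20x/P]$. By Ramar\'e's identity,
\[
F^*:=\sum_P\alpha_P*\beta_P=f-E\qquad\text{on }(x/2,20x].
\]
Here $|E|\le1$, and $E(n)=0$ unless $\omega_1(n)=0$ or $p^2\mid n$ for some $p>Q^4$. Put $\sigma:=L^{3\delta-1}$. Upper bound sieves of dimensions one and two give
\begin{equation}\label{eq:E}
\sum_{x<n\le16x}|E(n)|^2\ll\sigma x,\qquad\sum_{x-H\le n\le16x}|S_HE(n)|^2\ll(H\sigma+H^2\sigma^2)x.
\end{equation}

Write $\alpha_P=\phi_1+\phi_2$ by Lemma \ref{lem:decomp} with $S=Z$, both parts being restricted to $[x/(4P),20x/P]$. Then \eqref{eq:orth} applies to $\phi_1*\beta_P$, with $\nu=2+2|\phi_2|^2$ on this interval.

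To treat $\phi_2*\beta_P$, fix a product $v$ in the support of $(f1_{\mc U})*\beta_0$, a prime $p\in(P,2P]$, and a basic function of level $Z$ with modulus $k$. What remains is, up to a unimodular constant, a sum of $\gamma(w)w^{it}(1+h/(vw))^{it}$ over a progression whose modulus divides $pk$. Since $|t|\le xZ$, partial summation and Lemma \ref{lem:decomp} bound it by $O(ZL^2W/Z^{10})$. The total contribution is $O(x/Z)$. Summing over $P$, we obtain
\begin{equation}\label{eq:offdiag}
\sum_n\Phi(n)F^*(n+h)\ll xL^{-22}\qquad(0<|h|\le L^2).
\end{equation}

\emph{Conclusion.} By \eqref{eq:offdiag}, \eqref{eq:norms} and \eqref{eq:E},
\[
\frac1H\sum_nS_H\Phi(n)\,S_HF^*(n)=\sum_n\Phi(n)f(n)+O(x\sqrt\sigma).
\]
On the other hand, $|S_Hf|\le2L^{1-20\delta}$ by hypothesis. So by \eqref{eq:short} and \eqref{eq:E} the left side is
\[
\ll x\big(L^{1-20\delta}H^{-1/2}+\sqrt\sigma+\sigma H^{1/2}\big)\ll xL^{-8\delta}.
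\]
Comparison with \eqref{eq:signal} completes the proof.
\end{proof}

We need one fact about characters. It follows from the bound $\prod_{p>u}|1-\chi(p)p^{-s}|^{-1}\ll1$ of Koukoulopoulos \cite[Section 4]{Ko}, taken at $s=1+1/\log v-it$.

\begin{lemma}\label{lem:char}
Let $v\ge u\ge3$, let $\chi$ have modulus at most $u^2$, and let $|t|\le\exp((\log u)^{5/4})$. Then $\sum_{u<p\le v}\Re(\chi(p)p^{it})/p\le O(1)$, unless $\chi$ is principal and $|t|\le1/\log u$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
Let $W$ run over the numbers $2^jX^{1/2}\le X^{3/4}$, $j\ge0$. Put $g:=\sum_Wg_W$, and let $f_1$ be the restriction of $f$ to the rough integers in $\bigcup_W(W,2W]$. Write $\|\phi\|_*^2:=\sum_w|\phi(w)|^2/w$. Then
\[
\|f_1-g\|_*^2\ll L^{1-6\delta},\qquad\|g\|_*^2\asymp\|f_1\|_*^2\asymp L/\log L.
\]
In the rest of the proof, $p$ runs over $(z_1,z_2]$. We have $\|f_1(p\,\cdot)-f(p)f_1\|_*^2\ll\log p$, as only the two ends of the range contribute. An integer up to $X$ has at most $L^{\delta/3}$ such prime factors, so $\sum_pp^{-1}\|(f_1-g)(p\,\cdot)\|_*^2\le L^{\delta/3}\|f_1-g\|_*^2$. Hence
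\begin{equation}\label{eq:eigen}
\sum_p\frac1p\|g(p\,\cdot)-f(p)g\|_*^2\ll L^{1-\delta/9}.
\end{equation}

Let $k_0$ be the least common multiple of the moduli occurring in $g$. Each of them is at most $Z^{11}<z_1$. Replace each basic function in $g$ by $1_I(u)1_{n\equiv c\pmod k}u^{it}$. This gives a function $\mc G(u,n)$ on $\mb R_{>0}\times\mb Z/k_0\mb Z$, which we equip with $du/u$ times the uniform probability measure. Expand the squares and apply Lemma \ref{lem:vdc}. It shows that, up to errors $O(X^{-c_0/2})$, the quantities $\|g\|_*^2$ and $\|g(p\,\cdot)-f(p)g\|_*^2$ are the squared $L^2$ norms of $\mc G$ and of $\mc G(pu,pn)-f(p)\mc G(u,n)$.

The group $\mb R_{>0}\times(\mb Z/k_0\mb Z)^\times$ acts unitarily by dilations. The spectral measure of $\mc G$ lives on pairs $(t,\chi)$ with $\chi$ of conductor at most $Z^{11}$, and has total mass $\asymp L/\log L$. The part with $|t|>X^3$ has mass $o(1)$, since the Mellin transform of $\mc G$ is $\ll X^{o(1)}/|t|$ there. So \eqref{eq:eigen} yields $|t|\le X^3$ and a primitive $\chi$ of conductor at most $z_1$ with
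\begin{equation}\label{eq:close}
\sum_p\frac{|\chi(p)p^{it}-f(p)|^2}p=o(1).
\end{equation}

As $f^2=1$, we also have $\sum_p|\chi(p)^2p^{2it}-1|^2/p=o(1)$, whereas $\sum_p1/p\to\infty$. By Lemma \ref{lem:char}, $\chi$ is real and $|t|\le1/\log z_1$. Suppose that $|t|\log z_2\ge\eta$ for a fixed $\eta\in(0,1)$, and put $v:=\max(\log z_1,\eta/(2|t|))$. The primes with $v<\log p\le2v$ have $2|t|\log p\in[\eta,4]$, so they contribute $\gg_\eta1$ to the last sum, which is impossible. Thus $|t|\log z_2=o(1)$, and $\sum_p|p^{it}-1|^2/p=o(1)$. The theorem now follows from \eqref{eq:close}.
\end{proof}

\subsection{Reduction to modified characters}

We now change notation and put $L:=\log N$. Fix $0<\varepsilon<1/10$, and suppose for a contradiction that for arbitrarily large $N$ some $f$ satisfies
\[
|M_f(u)|\le C:=L^{1/2-\varepsilon}\qquad(u\le N).
\]
Put $\delta:=\varepsilon/10$, $z:=\exp(L^{1/2})$ and $N_1:=\exp(L^{1-\delta/9})$.

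Let $L_0:=L$ and $L_{i+1}:=L_i^{1-\delta/9}$, and let $I=O(1)$ be the last index with $L_I\ge L^{1/2}$. For $i\le I$, Theorem \ref{thm:inverse} applies with $X=e^{L_i}$. It gives a character $\chi_i$ of conductor at most $e^{L_{i+3}}$ that is close to $f$ on the primes in $(e^{L_{i+3}},e^{L_{i+1}}]$. Lemma \ref{lem:char}, applied to $\chi_i\chi_{i+1}$ on $(e^{L_{i+3}},e^{L_{i+2}}]$, shows that $\chi_i=\chi_{i+1}$. We obtain one real primitive character $\chi$, of conductor $q\le e^{L_{I+3}}=z^{o(1)}$, such that the set $\mc B:=\{p\nmid q:f(p)=-\chi(p)\}$ satisfies
\begin{equation}\label{eq:thin}
\sum_{p\in\mc B,\ z<p\le N_1}\frac1p=o(1).
\end{equation}

\begin{lemma}[Few small exceptional primes]\label{lem:rotate}
Let $r:=\lceil10C\rceil$. Then $\mc B$ contains at most $3r$ primes up to $z$.
\end{lemma}

\begin{proof}
Otherwise choose distinct $p_1,\dots,p_r\in\mc B\cap(2r,z]$. Consider the $n$ satisfying
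\[
n\equiv0\pmod{q\,(2r)!^2},\qquad n+j\equiv p_j\pmod{p_j^2}\quad\text{for each }j\le r\text{ with }f(j)=-1.
\]
They form one class to a modulus $D\le z^{3r}$. Let $\mc S$ be the set of $1\le n\le N_1-r$ in this class for which no prime $p\le z$ with $p\nmid D$ divides $(n+1)\cdots(n+r)$.

For $n\in\mc S$ and $j\le r$, write $n+j=jm_j$. Then $m_j\equiv1\pmod{q\,(2r)!}$, so $\chi(m_j)=1$. The $z$-smooth part of $m_j$ is $p_j$ if $f(j)=-1$, and is $1$ otherwise. Hence $f(n+j)=1$, unless $n+j$ has a prime factor in $\mc B\cap(z,N_1]$.

We count $\mc S$ by Brun's pure sieve, truncated after about $10r\log L$ primes. Each sifting prime exceeds $2r$ and removes $r$ classes, and $\sum_{p\le z}r/p\le r\log L$. So the expected proportion of survivors is at least $L^{-2r}$, the truncation error in this proportion is $O(L^{-13r})$, and the remainders total at most $(rz)^{11r\log L}$. The same count applies with an extra condition $p\mid n+j$. Putting $E:=z^{30r\log L}=N_1^{o(1)}$, we find that $\mc S$ is non-empty and that
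\[
\#\{n\in\mc S:p\mid n+j\}=(1+o(1))|\mc S|/p
\]
uniformly for $j\le r$ and $z<p\le N_1/E$.

On average over $\mc S$, these primes already contribute $(1-o(1))\log N_1$ to $\log(n+j)\le\log N_1$. So only $o(|\mc S|)$ values of $n+j$ have a prime factor exceeding $N_1/E$. By \eqref{eq:thin}, the mean of $f(n+j)$ over $\mc S$ is $1-o(1)$, uniformly in $j$. Thus some $n$ has $M_f(n+r)-M_f(n)\ge r/2>2C$, a contradiction.
\end{proof}

\subsection{The case of modified characters}

Let $\mc B_0:=\mc B\cap[1,z]$. On $[1,z]$ we have $f=\chi*g$, where $g$ is the multiplicative function with $g(p^k)=f(p)^k$ for $p\mid q$, with $g(p^k)=2f(p)^k$ for $p\in\mc B_0$, and with $g(p^k)=0$ otherwise ($k\ge1$). By Lemma \ref{lem:rotate}, only $o(\log z)$ primes are involved. Hence
\begin{equation}\label{eq:g}
\sum_d\frac{|g(d)|}{d^{1/4}}=z^{o(1)},\qquad\mathfrak m:=\sum_d\frac{g(d)\chi(d)}d=\prod_{p\in\mc B_0}\frac{p-1}{p+1}\gg(\log L)^{-2}.
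\end{equation}
For $u\le z$ we have $M_f(u)=\sum_dg(d)S(u/d)$, where $S(u):=\sum_{n\le u}\chi(n)$. If $q=1$, this gives $M_f(z)=\mathfrak mz+O(z^{1/2})$, which is absurd. So $q>1$. Then $S$ has period $q$, and its Fourier coefficient at $b/q\ne0$ is $\chi(-b)\tau(\chi)/(2\pi ib)$, where $\tau(\chi)$ is the Gauss sum.

Fix a prime dividing $q$, and let $\varpi$ be its least power that is at least $100$. Let $J$ be maximal with $\varpi^J\le z^{1/10}$, so that $J\gg\log z/\log(100q)$. We claim that for $\theta=b/(q\varpi^j)$, with $(b,\varpi)=1$ and $1\le j\le J$,
\begin{equation}\label{eq:coeff}
\frac1z\int_0^zM_f(u)e(-\theta u)\,du=\mathfrak m\,f(\varpi)^j\,\frac{\chi(-b)\tau(\chi)}{2\pi ib}+O(z^{-1/4}).
\end{equation}
Indeed, the periodic function $S(u/d)e(-\theta u)$ has mean zero unless $d=\varpi^jd'$ with $(d',q)=1$. In that case its mean is $\chi(-bd')\tau(\chi)/(2\pi ibd')$. Its average over $[0,z]$ differs from its mean by $O(q^2\varpi^j\min(d/z,1/d))$, by periodicity for the first bound and integration by parts for the second. Summing with \eqref{eq:g} gives \eqref{eq:coeff}.

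We integrate $M_f$ against the Riesz product
\[
\mc R(u):=\prod_{j=1}^J\Big(1+\Re\,\omega_je\Big(-\frac u{q\varpi^j}\Big)\Big)\ge0.
\]
Here $|\omega_j|=1$ is chosen so that $\omega_j$ times the main term of \eqref{eq:coeff} with $b=1$ is positive. The Fourier coefficients of $\mc R$ have absolute sum at most $2^J\le z^{1/60}$. So its mean over $[0,z]$ is $1+o(1)$, and the errors in \eqref{eq:coeff} contribute $o(1)$.

Each linear term of $\mc R$ contributes $\mathfrak m\sqrt q/(2\pi)$. For $k\ge1$, the terms with largest index $j$ and smallest index $j-k$ have coefficients of absolute sum $2^{k-1}$, and frequencies $b/(q\varpi^j)$ with $|b|\ge\varpi^k/2$ and $(b,\varpi)=1$. For each $j$ they contribute at most $\sum_{k\ge1}(2/\varpi)^k\le1/49$ times the linear term. The constant term contributes at least $-C$. Since $|M_f|\le C$, we conclude that
\[
C\gg J\mathfrak m\sqrt q\gg\frac{\log z}{(\log L)^2}=\frac{L^{1/2}}{(\log L)^2}.
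\]
This contradiction proves Theorem \ref{thm:lower}. \qed

\section{Proof of Theorem \ref{thm:upper}}

In this section, implied constants may depend on $q$. Let $\chi$ be the Legendre symbol modulo $q$, and let $f_0$ be completely multiplicative with $f_0(q)=1$ and $f_0(p)=\chi(p)$ for $p\ne q$. Sorting integers by the power of $q$ dividing them shows that $f_0$ has sum $O(\log H)$ over any interval of length at most $H$, for $H\ge2$.

Write $L:=\log N$ and $G:=G_q(N)$, and put
\[
r:=\lceil10\sqrt{L\log G}\rceil,\quad s:=\lceil3r\log L\rceil,\quad K:=2^r,\quad E:=\lceil5\log L\rceil,\quad H:=K^{10E+10}.
\]
Then $\log H\asymp s$, and we want discrepancy $O(s)$. If $H^3\ge N$, then $f_0$ will do, so assume that $H^3<N$.

The construction has one stage for each integer $g$ with $H^3\le K^g<N$. Stage $g$ deals with $\mc I_g:=(K^g,K^{g+1}]$. For these $g$ we have $g\le L$ and $G^{10g}\le K$, and also $K^{-r}\le N^{-10}$. Put
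\[
D_g:=K^{10(E-\lfloor\log g/\log(5/4)\rfloor)}.
\]
This is non-increasing in $g$, it satisfies $K^{10}\le D_g\le H/K^{10}$, and
\begin{equation}\label{eq:D}
D_{g'}\ge K^{10}D_g\qquad\text{if }g\ge5g'/4.
\end{equation}
We start from $f_0$ and \emph{flip} its sign at certain primes. Let $f_g$ be the completely multiplicative function at the start of stage $g$.

\subsection{Moves}

Order the squarefree integers by the size of $\sum_{p\mid k}2^{\pi(p)}$, and write $\prec$ for this order. For $i>1$, the squarefree divisors of $i$ fall into consecutive pairs $k,kp$, where $p$ is the least prime factor of $i$. So the partial sums of $\mu(k)$ over $k\mid i$, taken in this order, lie in $\{-1,0,1\}$ and end at $0$.

A \emph{move} at stage $g$ has a position $y\in\mc I_g$ and a sign $\sigma$. For each squarefree $k\le K^{g/2}$, it flips a previously unflipped prime $p_k$ with $\chi(p_k)=-\sigma\mu(k)f_0(k)$, taken from the \emph{slot}
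\[
J_k(y):=k(y+o_k)+(0,D_g],\qquad o_k:=D_g\sum_{\substack{k'\prec k\\ k'\le K^{g/2}}}\frac1{k'}.
\]
The numbers $p_k/k$ lie in $(y,y+LD_g]$ and increase in the order $\prec$.

Call a multiple $jp_k$ \emph{near} if $jk\le K^{g/2}$, and \emph{far} otherwise. Far multiples exceed $K^{3g/2}$. The \emph{pattern} of the move is the function $c$, supported on its near multiples, given by
\[
c(jp_k):=-2f_0(jp_k)=2\sigma\mu(k)f_0(jk).
\]
The near multiples with $jk=i$ lie in $(iy,i(y+LD_g)]$, in the order $\prec$, and these intervals are disjoint. Therefore
\begin{equation}\label{eq:pattern}
\sum_{n\le x}c(n)=2\sigma1_{y\le x}+O\big(1_{x\in\bigcup_i[iy,\,i(y+LD_g)]}\big).
\end{equation}

A near multiple $jp$ has $j<\sqrt p$, so no integer is a near multiple of two flipped primes. Consequently,
\begin{equation}\label{eq:linear}
f_g-f_0-\sum_{\text{moves before stage }g}c\quad\text{is $O(1)$, and is supported on far multiples.}
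\end{equation}

\subsection{The construction}

At the start of stage $g$, consider the dyadic intervals $I=(al,(a+1)l]\subset\mc I_g$, where $1\le l\le H$ is a power of $2$. Call $I$ \emph{light} if it meets the patterns of fewer than $s$ earlier moves, and contains far multiples of fewer than $s$ flipped primes. Let $\ell(x)$ be the length of the largest light interval containing $x$, or $1/2$ if there is none. We impose a stopping rule.
\begin{enumerate}
\item[(S1)] Stop if $\ell(x)<K^6D_g$ for some $x\in\mc I_g$.
\end{enumerate}
Otherwise the maximal light intervals, which we call \emph{blocks}, partition $\mc I_g$. All flipped primes exceed $H$. So by \eqref{eq:pattern} and \eqref{eq:linear}, $f_g$ has sum $O(s)$ over any subinterval of a block.

Assume inductively that $M_{f_g}(K^g)\ll s$. Assign $O(s)$ signed moves to each block, so that at the right endpoint $x$ of every block
\begin{equation}\label{eq:balance}
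\Big|M_{f_g}(x)+2\sum_{\text{moves in blocks up to }x}\sigma\Big|\le1.
\end{equation}
Perform these moves one at a time. For each move, first draw its position $y$ uniformly from its block, independently of the other draws. Its \emph{zone} is the union of its slots and of the intervals $[iy,i(y+LD_g)]$ with $i\le K$.
\begin{enumerate}
\item[(S2)] Stop if some interval $[n,n+1]$, $n\in\mb N$, now meets the zones of $r$ moves of this stage.
\end{enumerate}
Otherwise draw each $p_k$ uniformly from the unflipped primes of the required sign in its slot.

All slots lie in $(0,N^2]$, and the slots of one move are disjoint. Slots are no longer than those of earlier moves, so by (S2) each slot contains $O(rL)$ flipped primes. It therefore contains at least $D_g/(2G)$ available primes, and
\begin{equation}\label{eq:prob}
\text{any given prime is drawn from a slot with conditional probability at most }2G/D_g.
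\end{equation}

Suppose that the construction never stops, and let $f$ be the final function. On $[1,K^{g+1}]$, it equals $f_g$ plus the patterns of the moves of stage $g$. For $x\in\mc I_g$, rule (S2) ensures that the error in \eqref{eq:pattern} is non-zero for fewer than $r$ of these moves. So \eqref{eq:balance} gives $M_f(x)\ll s$ on $\mc I_g$, and $|M_f(K^{g+1})|\le1+O(r)$, which continues the induction. On $[1,H^3]$ we have $f=f_0$, and $H^3\ge\exp(\sqrt L)$. Thus $f$ satisfies Theorem \ref{thm:upper}.

\subsection{The construction rarely stops}

\begin{lemma}\label{lem:count}
Let $\xi_1,\xi_2,\dots$ be a finite adapted sequence of $\{0,1\}$-valued random variables. Suppose that $\mb P(\xi_m=1\mid\text{past})\le\pi_m$, with $\pi_m$ determined by the past, and that $\|\sum_m\pi_m\|_r\le\eta$, where $\eta\ge N^{-2}$. Then $\mb P(\sum_m\xi_m\ge s)\le2\eta^r$.
\end{lemma}

\begin{proof}
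We may assume that $\eta\le1$. Let $P_j:=\mb P(\sum_m\xi_m\ge j)$. Summing over the time of the $(j+1)$th success and using H\"older's inequality, we get
\[
P_{j+1}\le\mb E\Big(1_{\sum\xi_m\ge j}\sum_m\pi_m\Big)\le P_j^{1-1/r}\eta.
\]
Hence $P_s\le\eta^{r(1-(1-1/r)^s)}\le\eta^{r(1-L^{-3})}\le2\eta^r$.
\end{proof}

For $x\in\mc I_g$ put $\Xi(x):=1/\ell(x)$, with $\Xi(x):=0$ if the construction stopped before stage $g$.

\begin{lemma}[The blocks stay long]\label{lem:long}
For $x\in\mc I_g$ we have $\|\Xi(x)\|_r\le\rho_g:=G^{10g}/(K^8D_g)$.
\end{lemma}

\begin{proof}
We use induction on $g$. Fix a dyadic interval $I\subset\mc I_g$ of length $l\le H$. Let $\mc P$ be the set of primes dividing some element of $I$, so that $|\mc P|\le2Ll$.

We first count the moves whose patterns meet $I$. Such a move flips a prime of $\mc P$. A block of length $\ell$ carries $O(s)$ moves, each with a uniform position. By \eqref{eq:prob}, the conditional probabilities therefore sum to
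\[
\ll\sum_{g'<g}\ \sum_{p\in\mc P}\ \sum_{k}\frac G{D_{g'}}\int_{\{y\in\mc I_{g'}:\ p\in J_k(y)\}}s\,\Xi(y)\,dy.
\]
Each range of integration is a fixed set of measure at most $D_{g'}/k$. By Minkowski's inequality and induction, this sum has $L^r$ norm $\ll L^3Gs\,l\rho_{g-1}$. Since $s\ll L\le G$ and $\rho_{g-1}\le\rho_g/G^{10}$, the norm is at most $l\rho_g/G^4$.

Next we count the flipped primes with a far multiple in $I$. Such a prime comes from a stage $g'$ with $3g'/2<g+1$, so \eqref{eq:D} applies. By (S2), a given prime lies in fewer than $r$ slots used at that stage. We now apply \eqref{eq:prob} one prime at a time. The conditional probabilities sum to at most
\[
L\cdot|\mc P|\cdot r\cdot\frac{2G}{K^{10}D_g}\le\frac{l\rho_g}{G^4}.
\]

By Lemma \ref{lem:count}, the probability that stage $g$ is reached and $I$ is not light is at most $4(l\rho_g/G^4)^r$. Summing over the powers of two $l\le H$, we obtain
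\[
\mb E\,\Xi(x)^r\le H^{-r}+\sum_l(2/l)^r\cdot4(l\rho_g/G^4)^r\le\rho_g^r.\qedhere
\]
\end{proof}

We have $K\rho_g\le1/(K^6D_g)$. So by Lemma \ref{lem:long} and Markov's inequality, a given integer $x$ triggers (S1) with probability at most $K^{-r}\le N^{-10}$.

Suppose that (S1) is not triggered at stage $g$. For a given $n$, the positions whose zone meets $[n,n+1]$ form a set of measure $O(KLD_g)$. The expected number of moves with such a position is $\ll KLD_g\cdot s/(K^6D_g)$, and so is at most $1/K$. The positions are independent, so $r$ of them fall in this set with probability at most $K^{-r}\le N^{-10}$.

There are at most $L$ stages, and at most $N^2$ values of $x$ or $n$ for each. So with positive probability the construction never stops. This proves Theorem \ref{thm:upper}. \qed

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
Part a) follows at once from Theorems \ref{thm:lower} and \ref{thm:upper}.

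For b), suppose that $f$ has been defined on $[1,N_j]$. By quadratic reciprocity and Dirichlet's theorem, there is an odd prime $q>N_j$ with $(\frac pq)=f(p)$ for all $p\le N_j$. Take $N_{j+1}$ large in terms of $q$ and $j$. By Theorem \ref{thm:upper} and \eqref{eq:gaps}, $f$ extends to $[1,N_{j+1}]$ with all partial sums at most $(\log N_{j+1})^{1/2+1/j}$ in absolute value. The resulting function has the required upper bound along the sequence $N_j$, and Theorem \ref{thm:lower} gives the lower bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCC} P. Borwein, S. K. K. Choi and M. Coons, \emph{Completely multiplicative functions taking values in $\{-1,1\}$}, Trans. Amer. Math. Soc. 362 (2010), 6279--6291.

\bibitem{CGT} R. Y. Chen, A. Gittens and J. A. Tropp, \emph{The masked sample covariance estimator: an analysis using matrix concentration inequalities}, Inf. Inference 1 (2012), 2--20.

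\bibitem{Er} P. Erd\H{o}s, \emph{Some unsolved problems}, Michigan Math. J. 4 (1957), 291--300.

\bibitem{HR} H. A. Helfgott and M. Radziwi\l\l, \emph{Expansion, divisibility and parity}, arXiv:2103.06853.

\bibitem{Hu} S. D. Hughes, \emph{Two-point Chowla and multiplicative functions at shifted primes}, arXiv:2612.15815.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem{KMPT} O. Klurman, A. P. Mangerel, C. Pohoata and J. Ter\"av\"ainen, \emph{Multiplicative functions that are close to their mean}, Trans. Amer. Math. Soc. 374 (2021), 7967--7990.

\bibitem{Ko} D. Koukoulopoulos, \emph{Pretentious multiplicative functions and the prime number theorem for arithmetic progressions}, Compos. Math. 149 (2013), 1129--1149.

\bibitem{LGS} R. Le Bras, C. P. Gomes and B. Selman, \emph{On the Erd\H{o}s discrepancy problem}, in: Principles and Practice of Constraint Programming, Springer, 2014.

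\bibitem{Li} J. D. Lichtman, \emph{Improved bounds for the binary Chowla conjecture}, arXiv:2611.28392.

\bibitem{LWW} G. L\"u, Z. Wang and J. Wu, \emph{On the Hardy--Littlewood--Chowla conjecture}, arXiv:2610.20242.

\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016), 1015--1056.

\bibitem{McN} R. McNamara, \emph{Dynamical methods for the Sarnak and Chowla conjectures}, Ph.D. thesis, UCLA, 2021.

\bibitem{OAI} OpenAI, \emph{The Poisson--Dirichlet law for prime predecessors}, preprint, 2026.

\bibitem{Pi} C. Pilatte, \emph{Improved bounds for the two-point logarithmic Chowla conjecture}, arXiv:2310.19357.

\bibitem{Tao} T. Tao, \emph{The Erd\H{o}s discrepancy problem}, Discrete Anal. (2016), Paper No. 1.

\bibitem{TT} T. Tao and J. Ter\"av\"ainen, \emph{Quantitative correlations and some problems on prime factors of consecutive integers}, arXiv:2512.01739.

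\end{thebibliography}
\end{document}
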